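\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Sch}{\mathfrak{S}}

\title{Counting and sampling maximal chains in the weak order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a fully polynomial randomized approximation scheme for the number of reduced decompositions of an arbitrary permutation or signed permutation, and we generate an almost uniform reduced decomposition in polynomial time. The same is done for reduced pipe dreams and for the values of Schubert polynomials at positive points. These results come from a family of convex polytopes whose volumes compute weighted sums of reduced subwords. We then prove that counting reduced decompositions exactly is \#P-complete, already for separable permutations.
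\end{abstract}

\maketitle

\section{Introduction}

The maximal chains from the identity to an element $w$ in the weak order of a Coxeter group are the reduced decompositions of $w$. We denote their number by $r(w)$. Stanley introduced his symmetric functions in \cite{S1} to compute $r(w)$ in the symmetric group $S_n$. His work and that of Edelman and Greene \cite{EG} express $r(w)$ as a sum of numbers of standard tableaux. For vexillary permutations the sum has one term, and the hook walk \cite{GNW} then produces a uniform reduced decomposition. For $321$-avoiding permutations, $r(w)$ counts the standard tableaux of a skew shape \cite{BJS}. In general the sum may have superpolynomially many terms. To the best of our knowledge, no polynomial-time method was known to approximate $r(w)$ or to sample from these chains, and no hardness result was known either.

In \cite{Vi}, Viard describes the reduced decompositions in types $A$, $B$ and $\widetilde A$ as the \emph{peeling sequences} of valued digraphs, a notion which contains the linear extensions of a finite poset as a special case. Two theorems govern the enumeration of linear extensions. They can be approximately counted and sampled in polynomial time \cite{DFK,KKh}, and counting them exactly is \#P-complete \cite{BW}. In this paper we prove both statements for the weak order in types $A$ and $B$:
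\begin{itemize}
\item for every $w$ in $S_n$ or $B_n$, one can approximate $r(w)$ within a factor $1\pm\varepsilon$, and sample a reduced decomposition within total variation distance $\varepsilon$ of uniform, in randomized time polynomial in $n$ and $1/\varepsilon$ (Theorem~\ref{ThWeak});
\item computing $r(w)$ is \#P-complete, even for separable $w\in S_n$ (Theorem~\ref{ThHard}).
\end{itemize}
Both statements also hold for the number $\Sch_w(1,\dots,1)$ of reduced pipe dreams, studied in \cite{S4}. Complexity questions of this kind are surveyed by Pak in \cite{Pak}. The closest result we know is due to Dittmer and Pak \cite{DP}, who proved that counting the \emph{elements} of a weak order interval is \#P-complete.

Linear extensions are approximately counted through the volume of the order polytope, and the direct analogue of this polytope is not convex. For the longest element of $S_3$, it is the set of times $(t_{12},t_{13},t_{23})\in[0,1]^3$ with $t_{13}$ between $t_{12}$ and $t_{23}$. We proceed differently. We approximate $r(w)$ by a subword sum of Andersen--Jantzen--Soergel \cite{AJS} and Billey \cite{Bi} in a much larger Weyl group, and we show that such a sum is the volume of a corner of a string polytope. The tools for this step are classical. String polytopes are due to Littelmann \cite{L3} and Berenstein--Zelevinsky \cite{BZ}, and their volumes are degrees (see \cite{Ka}). Reading an equivariant multiplicity from the volume near a vertex is in the spirit of \cite{Ro}. Volume algorithms were applied to certain Littlewood--Richardson coefficients in \cite{Na}. Our approximation scheme does not cover type $\widetilde A$ or general Coxeter groups (see Question~\ref{Quest}).

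In Section~\ref{SecDef} we define the polytopes and state their two main properties, which are proved in Section~\ref{SecProofs}. Section~\ref{SecWeak} applies them to the weak order on $A_{n-1}$ and $B_n$, and to Schubert polynomials. Section~\ref{SecStan} uses Stanley symmetric functions to prove the hardness result, and is independent of the previous sections.

\section{Definition of a family of polytopes}\label{SecDef}

We first fix some notation. Let $\Phi\subset V$ be a root system of type $A$, $B$, $C$ or $D$ and of rank $n$, with simple roots $\alpha_i$ and Weyl group $W$. We write $w_0$ for the longest element, $N=\ell(w_0)$, and $\le$ for the Bruhat order (see \cite{BB}). Let $\rho$ be the half-sum of the positive roots, and let $\Delta$ be their product, seen as a polynomial function on $V^*$. All roots and coroots have height less than $2n$.

A \emph{fully polynomial randomized approximation scheme} (FPRAS) for a quantity $Z\ge 0$ is a randomized algorithm which, given $0<\varepsilon<1$, returns a number in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$ with probability at least $3/4$, in time polynomial in $1/\varepsilon$ and the size of the input. Taking a median of $O(\log (1/\delta))$ runs lowers the failure probability to $\delta$. The rank $n$ is always given in unary.

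\begin{definition}[Subword sums]\label{DefXi}
Let $s_{j_1}\cdots s_{j_m}$ be a reduced decomposition of $v\in W$, and set $\beta_k=s_{j_1}\cdots s_{j_{k-1}}(\alpha_{j_k})$. For $w\in W$, let
\[
\xi^w(v)=\sum_{K}\ \prod_{k\in K}\beta_k,
\]
where $K$ ranges over the sets of positions whose letters form a reduced decomposition of $w$. We write $\xi^w(v;y)$ for the value of this polynomial at $y\in V^*$.
\end{definition}

The polynomial $\xi^w(v)$ does not depend on the decomposition of $v$ \cite{AJS,Bi}, and it is nonzero exactly when $w\le v$.

We now recall string polytopes, in terms of Littelmann's paths. A \emph{path} is a piecewise linear map $\pi:[0,1]\to V$ with $\pi(0)=0$. It is \emph{$i$-dominant} if $\langle\pi(t),\alpha_i^\vee\rangle\ge0$ for all $t$. In that case, for an integer $a$ with $0\le a\le\langle\pi(1),\alpha_i^\vee\rangle$, we set
\begin{equation}\label{EqRootOp}
(f_i^a\pi)(t)=\pi(t)-\min\Big\{a,\ \min_{s\ge t}\langle\pi(s),\alpha_i^\vee\rangle\Big\}\,\alpha_i .
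\end{equation}
This is the $a$-th power of the root operator $f_i$ of \cite{L1,L2}. Indeed, let $M(t)$ be the minimum of $\langle\pi,\alpha_i^\vee\rangle$ on $[t,1]$ minus its minimum on $[0,1]$. Then $f_i$ subtracts $\min\{1,M(t)\}\alpha_i$ from $\pi(t)$, and replaces $M$ by $\max\{M-1,0\}$.

\begin{definition}[Strings]\label{DefString}
Let $\ii=(i_1,\dots,i_d)$ be a reduced word and $k\ge1$. A vector $a\in\mathbb Z^d$ is a \emph{$k$-string} for $\ii$ if the following process never fails.
\begin{enumerate}
\item Start with the path $\pi_d(t)=tk\rho$.
\item For $j=d,\dots,1$, check that the path $\pi_j$ is $i_j$-dominant and that $0\le a_j\le\langle\pi_j(1),\alpha_{i_j}^\vee\rangle$, then set $\pi_{j-1}=f_{i_j}^{a_j}\pi_j$.
\end{enumerate}
\end{definition}

We use the following known facts, in which $D_i=(1-e^{-\alpha_i})^{-1}(1-e^{-\alpha_i}s_i)$ is the Demazure operator.

\begin{Theorem}[Littelmann \cite{L1,L3}, see also \cite{BZ}]\label{ThLit}
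Let $\ii$ be a reduced word of length $d$.
\begin{enumerate}
\item There is a rational convex polytope $Q_\ii\subset\mathbb R^d$ such that, for all $k\ge1$, the $k$-strings are the integer points of $kQ_\ii$.
\item We have $\sum_a e^{k\rho-a_1\alpha_{i_1}-\cdots-a_d\alpha_{i_d}}=D_{i_1}\cdots D_{i_d}e^{k\rho}$, where the sum is over the $k$-strings.
\item Every path obtained from $t\mapsto tk\rho$ by root operators is a Lakshmibai--Seshadri path. In particular it has at most $N+1$ linear pieces, its velocities lie in $W(k\rho)$, and each of its break times is a rational number whose denominator divides $\langle k\rho,\alpha^\vee\rangle$ for some root $\alpha$.
\end{enumerate}
\end{Theorem}

For $a\in\mathbb R^d$ we set $\wt(a)=\rho-\sum_j a_j\alpha_{i_j}$.

\begin{definition}
Let $w,v\in W$ with $w\neq w_0$, and let $y\in V^*$ be such that all the $\alpha_i(y)$ are positive integers. Choose a reduced word $\ii$ of $w^{-1}w_0$, of length $d=N-\ell(w)$. We define
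\[
H(a)=\big(\rho+v\wt(a)\big)(y)\qquad\text{and}\qquad P(w,v,y)=\{a\in Q_\ii\mid H(a)\le1\}.
\]
\end{definition}

\begin{example}
In type $A_2$, take $w=s_1$ and $v=w_0=s_1s_2s_1$. Two subwords contribute, and $\xi^w(v)=\alpha_1+\alpha_2$. We have $\ii=(2,1)$, and $Q_\ii$ is given by $0\le a_2\le 1$ and $0\le a_1\le 1+a_2$. If $\alpha_1(y)=p$ and $\alpha_2(y)=q$, then $H(a)=pa_1+qa_2$. Thus $P(w,v,y)$ is a triangle of area $1/(2pq)$, and $2!\,\Delta(y)\vol P(w,v,y)=p+q$.
\end{example}

Here are the two main properties of these polytopes.

\begin{Theorem}\label{ThVol}
We have $\xi^w(v;y)=d!\,\Delta(y)\vol P(w,v,y)$.
\end{Theorem}

\begin{Theorem}\label{ThFPRAS}
There is an FPRAS for $\xi^w(v;y)$. Its input consists of the type and rank of $\Phi$, of two elements $w,v\in W$, and of a rational point $y$ such that $\alpha_i(y)\ge0$ for all $i$ and $\beta_k(y)>0$ for all the roots $\beta_k$ attached to $v$ in Definition~\ref{DefXi}.
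\end{Theorem}

\section{Proofs}\label{SecProofs}

Both proofs need some explicit points of $Q_\ii$, which we construct first. Throughout this section, $\ii$ is a reduced word of $u=w^{-1}w_0$.

\begin{lemma}\label{LemPoints}
\begin{enumerate}
\item We have $Q_\ii\subseteq[0,2n]^d$, and $\wt(Q_\ii)$ lies in the convex hull of $W\rho$.
\item For every $z\le u$, one can compute in polynomial time an integer point $p(z)\in Q_\ii$ with $\wt(p(z))=z\rho$.
\item The points $p(s_{i_1}\cdots s_{i_j})$, for $0\le j\le d$, are the vertices of a simplex $\Sigma$ of volume $1/d!$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{ThLit}(3), each endpoint $\pi_j(1)$ lies in the convex hull of $W(k\rho)$. This gives (1) for rational points, which are dense in $Q_\ii$.

For (2), set $z_0=z$, and let $z_j$ be the shorter of $z_{j-1}$ and $s_{i_j}z_{j-1}$. The lifting property gives $z_j\le s_{i_{j+1}}\cdots s_{i_d}$, so that $z_d=Id$. Set $a_j=\langle z_j\rho,\alpha_{i_j}^\vee\rangle$ if $z_j\ne z_{j-1}$, and $a_j=0$ otherwise. The straight path to $z_j\rho$ is $i_j$-dominant because $s_{i_j}z_j>z_j$. By \eqref{EqRootOp}, the operator $f_{i_j}^{a_j}$ sends it to the straight path to $z_{j-1}\rho$. Hence $p(z):=a$ is a $1$-string of weight $z\rho$.

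If $z=s_{i_1}\cdots s_{i_j}$ with $j\ge1$, this construction gives $a_j=1$ and $a_l=0$ for $l>j$. Since $p(Id)=0$, point (3) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{ThVol}}

The group $W$ acts on functions on $V^*$ by $(z\phi)(\eta)=\phi(z^{-1}\eta)$. Let $A_i=\alpha_i^{-1}(1-s_i)$ be the divided difference operators. They satisfy $A_i^2=0$ and the braid relations. So $A_x$ is defined for $x\in W$, and $A_xA_{x'}$ equals $A_{xx'}$ if the lengths add and $0$ otherwise. We can write
\[
A_x=\sum_{z\le x}c_{x,z}\,z,
\]
where $c_{x,z}$ is a rational function, homogeneous of degree $-\ell(x)$, with poles only on root hyperplanes. The next lemma is a form of the duality of Kostant and Kumar \cite{KK}.

\begin{lemma}\label{LemDual}
For $z=v^{-1}w_0$, we have $v(c_{u,z})=(-1)^d\,\xi^w(v)/\Delta$.
\end{lemma}

\begin{proof}
As $s_i=1-\alpha_iA_i$, we have $xs_i=x-x(\alpha_i)\,xA_i$ for all $x\in W$. By induction on $\ell(v)$, this gives
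\begin{equation}\label{EqExpand}
v=\sum_{x\in W}(-1)^{\ell(x)}\xi^x(v)A_x .
\end{equation}
Taking $v=w_0$ shows that $c_{w_0,w_0}=(-1)^N/\Delta$. For general $v$, multiply \eqref{EqExpand} by $A_u$ on the right, and compare the coefficients of the group element $w_0$. On the left side we find $v(c_{u,z})$. On the right side only $x=w$ contributes, and we find $(-1)^{\ell(w)+N}\xi^w(v)/\Delta$.
\end{proof}

Let $\eta\in V^*$ lie on no root hyperplane. Evaluate the identity of Theorem~\ref{ThLit}(2) at $\eta/k$, divide it by $k^d$, and let $k\to\infty$. The left side is a Riemann sum over $Q_\ii$, which has dimension $d$ by Lemma~\ref{LemPoints}. On the right side, each $k^{-1}D_i$ tends to $A_i$ after this rescaling. We obtain
\begin{equation}\label{EqIntegral}
\int_{Q_\ii}e^{\wt(a)(\eta)}\,da=\sum_{z\in W}c_{u,z}(\eta)\,e^{(z\rho)(\eta)} .
\end{equation}

Now set $\eta=-v^{-1}y$ and $H_z=(\rho+vz\rho)(y)$. Applying \eqref{EqIntegral} to $t\eta$ for $t>0$, and multiplying by $e^{-t\rho(y)}$, we get
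\[
\int_{Q_\ii}e^{-tH(a)}\,da=t^{-d}\sum_{z\in W}c_{u,z}(\eta)\,e^{-tH_z}.
\]
By uniqueness of the Laplace transform, for all real $s$ we have
\[
\vol\{a\in Q_\ii\mid H(a)\le s\}=\frac1{d!}\sum_{z\in W}c_{u,z}(\eta)\max\{s-H_z,0\}^d .
\]
The vector $\rho+vz\rho$ is the sum of the positive roots $\alpha$ such that $(vz)^{-1}\alpha$ is positive. Therefore $H_z=0$ for $z=v^{-1}w_0$, and $H_z\ge1$ for every other $z$. For $s=1$ only the term $z=v^{-1}w_0$ remains. By homogeneity and Lemma~\ref{LemDual},
\[
c_{u,z}(\eta)=(-1)^d\,v(c_{u,z})(y)=\xi^w(v;y)/\Delta(y).
\]
This proves Theorem~\ref{ThVol}.

\subsection{Proof of Theorem~\ref{ThFPRAS}}

We use the theorem of Dyer, Frieze and Kannan \cite{DFK}, in the following form. Let $P\subset\mathbb R^d$ be a convex body given by a membership oracle for rational points. Assume that we are also given a rational point $c$ and positive rational numbers $R_1<R_2$, such that $P$ contains the ball of center $c$ and radius $R_1$ and is contained in the ball of center $c$ and radius $R_2$. Then $\vol P$ has an FPRAS, whose running time is polynomial in $d$, $1/\varepsilon$ and the binary lengths of $c$, $R_1$ and $R_2$.

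The polytope $Q_\ii$ may have many facets, so we check the two hypotheses without listing them. Below, ``polynomial'' refers to $n$ and the binary length of the data.

\begin{lemma}\label{LemOracle}
Membership of a rational point in $P(w,v,y)$ can be decided in polynomial time.
\end{lemma}

\begin{proof}
The inequality $H(a)\le1$ is checked directly. Let $k$ be a common denominator of the coordinates of $a$. By Theorem~\ref{ThLit}(1), we have $a\in Q_\ii$ if and only if $ka$ is a $k$-string, so we run the process of Definition~\ref{DefString}. By Theorem~\ref{ThLit}(3), every path met along the way has at most $N+1$ pieces, with velocities in $W(k\rho)$ and break times of denominator at most $2nk$. Its description thus has length polynomial in $n$ and $\log k$. Each of the $d$ steps is a single application of \eqref{EqRootOp}, which takes polynomial time on such a description.
\end{proof}

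\begin{lemma}\label{LemBall}
If $w\le v$, one can compute in polynomial time a ball of radius $\big(2\rho(y)(d+1)(2nd)^d\big)^{-1}$, with rational center, contained in $P(w,v,y)$.
\end{lemma}

\begin{proof}
The simplex $\Sigma$ has volume $1/d!$ and edges of length at most $2nd$. Its heights are therefore at least $(2nd)^{-d}$, and it contains the ball of radius $(d+1)^{-1}(2nd)^{-d}$ around its barycenter.

Since $w\le v$, we have $v^{-1}w_0\le u$. The point $p=p(v^{-1}w_0)$ of $Q_\ii$ satisfies $H(p)=0$. By Lemma~\ref{LemPoints}(1), we have $H\le2\rho(y)$ on $Q_\ii$. As $H$ is affine and $Q_\ii$ is convex, $P(w,v,y)$ contains $p+\theta(\Sigma-p)$ for $\theta=1/(2\rho(y))\le1$.
\end{proof}

We can now conclude. The relation $w\le v$ is decided in polynomial time by the lifting property, and we return $0$ if it fails. If $w=v=w_0$, we return $\Delta(y)$.

Otherwise, by homogeneity we may assume that all the $\alpha_i(y)$ are integers, so that $\beta_k(y)\ge1$ for all $k$. Let $y_0$ be defined by $\alpha_i(y_0)=1$ for all $i$, and set $y'=Ky+y_0$ with $K=\lceil 8nN/\varepsilon\rceil$. Then $K\beta_k(y)\le\beta_k(y')\le(K+2n)\beta_k(y)$, and so
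\[
\xi^w(v;y)\ \le\ K^{-\ell(w)}\xi^w(v;y')\ \le\ e^{\varepsilon/4}\,\xi^w(v;y).
\]
By Theorem~\ref{ThVol}, it suffices to approximate $\vol P(w,v,y')$ within a factor $1\pm\varepsilon/4$. Lemmas~\ref{LemPoints}(1), \ref{LemOracle} and \ref{LemBall} provide the data required by \cite{DFK}. This proves Theorem~\ref{ThFPRAS}.

\section{Link with the weak order}\label{SecWeak}

In this section we apply Theorem~\ref{ThFPRAS} to maximal chains in the weak order, that is, to the peeling sequences of types $A$ and $B$ in \cite[\S4]{Vi}. We denote by $\Sch_w$ the Schubert polynomial of $w$.

\begin{Theorem}\label{ThWeak}
\begin{enumerate}
\item There is an FPRAS for $r(w)$, where $w$ is an arbitrary element of $S_n$ or $B_n$. Moreover, in time polynomial in $n$ and $1/\varepsilon$, one can generate a random reduced decomposition of $w$ whose law is within total variation distance $\varepsilon$ of the uniform law.
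\item There is an FPRAS for $\Sch_w(x_1,\dots,x_n)$, where $w\in S_n$ and the $x_i$ are positive rational numbers. In the same sense, one can generate a reduced pipe dream of $w$ with probability proportional to its monomial.
\end{enumerate}
\end{Theorem}

The link with subword sums is provided by the following lemma. Let $\mathbf c$ be a word containing each simple reflection exactly once. Let $r_m(w)$ be the number of sets of positions in $\mathbf c^m$ whose letters form a reduced decomposition of $w$.

\begin{lemma}\label{LemSweep}
Let $\ell=\ell(w)\ge1$ and $m=\ell+\lceil4\ell^2/\varepsilon\rceil$. Then
\[
r(w)\ \le\ \binom m\ell^{-1}r_m(w)\ \le\ e^{\varepsilon/4}\,r(w).
\]
\end{lemma}

\begin{proof}
An occurrence of a given word of length $\ell$ in $\mathbf c^m$ is determined by the weakly increasing sequence of the copies of $\mathbf c$ that it uses, and every strictly increasing sequence occurs. So the number of occurrences lies between $\binom m\ell$ and $\binom{m+\ell-1}\ell$. The ratio of these bounds is $\prod_{j<\ell}\big(1+\frac{2j}{m-j}\big)\le e^{\ell^2/(m-\ell)}$.
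\end{proof}

The word $\mathbf c^m$ is not reduced. However, we will obtain it by deleting letters from a reduced word of a group of rank $O(m+n)$, all of whose roots $\beta_k$ take the value $1$ at a suitable point $y$. Recall that a word is reduced if and only if all its roots $\beta_k$ are positive.

\subsection{Weak order on $A_{n-1}$}\label{SubA}

We work in $S_{p+m}$, with $\alpha_j=\ee_j-\ee_{j+1}$. For $1\le i\le m$, consider the word
\[
R_i=s_{p+i-1}\cdots s_{i+1}s_i .
\]
Starting from the identity and multiplying on the right by $R_1,\dots,R_m$ in turn, the word $R_i$ moves the entry $p+i$ to the left, past the entries $p,\dots,1$. The roots attached to its letters are thus $\ee_b-\ee_{p+i}$, for $b=p,\dots,1$. Hence $R_1\cdots R_m$ is a reduced decomposition of some $v$.

Take $p=m+n-1$, and let $y$ have its first $p$ coordinates equal to $1$ and the others equal to $0$. Then $\alpha_j(y)\ge0$ for all $j$, and $\beta_k(y)=1$ for all $k$. Given $w\in S_n$, let $\tilde w$ be its image under $s_j\mapsto s_{m+j}$. Each $R_i$ contains $s_{m+n-1}\cdots s_{m+1}$ as a factor, and its other letters occur in no reduced decomposition of $\tilde w$. Therefore
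\begin{equation}\label{EqA}
\xi^{\tilde w}(v;y)=r_m(w)\qquad\text{for }\mathbf c=s_{n-1}\cdots s_1 .
\end{equation}

\subsection{Weak order on $B_n$}

Let $M=m+n-1$. We use the root system of type $C_M$, with $\alpha_0=2\ee_1$ and $\alpha_j=\ee_{j+1}-\ee_j$ for $1\le j<M$. Its Weyl group is the group of signed permutations, and $s_0,\dots,s_{n-1}$ generate $B_n$. For $1\le i\le m$, set
\[
R'_i=s_0s_1\cdots s_{M-i}.
\]
The product $R'_1\cdots R'_{i-1}$ has window $[i,\dots,M,-(i-1),\dots,-1]$. The word $R'_i$ then negates the entry $i$ and moves it to the right, past $i+1,\dots,M$. The roots attached to its letters are $2\ee_i$ and $\ee_i+\ee_b$ for $i<b\le M$. Hence $R'_1\cdots R'_m$ is a reduced decomposition of some $v$.

For $y=(\frac12,\dots,\frac12)$, we have $\alpha_j(y)\ge0$ for all $j$, and $\beta_k(y)=1$ for all $k$. Each $R'_i$ begins with $s_0\cdots s_{n-1}$. So for all $w\in B_n$,
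\begin{equation}\label{EqB}
\xi^{w}(v;y)=r_m(w)\qquad\text{for }\mathbf c=s_0\cdots s_{n-1}.
\end{equation}

\subsection{Proof of Theorem~\ref{ThWeak}(1)}\label{SubSample}

By \eqref{EqA}, \eqref{EqB} and Theorem~\ref{ThFPRAS}, we can approximate $r_m(w)$ within a factor $1\pm\varepsilon/4$, in time polynomial in $m$, $n$ and $1/\varepsilon$. With Lemma~\ref{LemSweep}, this is an FPRAS for $r(w)$.

Sampling follows by the self-reduction of \cite{JVV}. In a uniform reduced decomposition of $w$, the last letter is the descent $s$ with probability $r(ws)/r(w)$, and the remaining word is then uniform for $ws$. Estimate all the $r(ws)$ within a factor $1\pm\delta$, with total failure probability at most $\delta\le\frac12$. Choose $s$ proportionally to these estimates, and continue with $ws$. Each step contributes at most $5\delta$ to the total variation distance, so it suffices to take $\delta=\varepsilon/(5\ell(w))$.

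\subsection{Schubert polynomials and proof of Theorem~\ref{ThWeak}(2)}

Take $p=m=n$ in Section~\ref{SubA}. By \cite{BJS,FS}, the reduced pipe dreams of $w\in S_n$ are the subwords of $R_1\cdots R_n$ which are reduced decompositions of $w$. The polynomial $\Sch_w(x)$ is their generating function, a letter of $R_i$ having weight $x_i$.

Let $y_1=\dots=y_n=0$, and let $y_{n+1}\ge\dots\ge y_{2n}$ be the numbers $-x_i$ sorted. Let $\sigma\in S_{2n}$ fix $1,\dots,n$ and satisfy $y_{\sigma(n+i)}=-x_i$, with equal values kept in their original order. Consider a reduced word of $\sigma$ followed by $R_1\cdots R_n$.

The roots attached to the first part are the inversions of $\sigma$, which are positive at $y$. The roots attached to $R_i$ are now the $\ee_b-\ee_{\sigma(n+i)}$ with $b\le n$, and they take the value $x_i$ at $y$. The whole word is thus a reduced decomposition of some $v$. The letters of $\sigma$ cannot be used by $w$, so that
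\[
\xi^w(v;y)=\Sch_w(x),
\]
and Theorem~\ref{ThFPRAS} applies.

Finally, if $s$ is the last letter of the word of $v$ and $\beta$ is its root, then $\xi^w(v)=\xi^w(vs)+\beta\,\xi^{ws}(vs)$, where the second term is present only when $ws<w$. The pair $(vs,y)$ still satisfies the hypotheses of Theorem~\ref{ThFPRAS}. We can therefore decide, from right to left, which letters belong to the subword, as in Section~\ref{SubSample}. This proves Theorem~\ref{ThWeak}.

\section{Stanley symmetric functions and exact enumeration}\label{SecStan}

We now show that approximation cannot be replaced by exact computation, unless every problem in \#P can be solved in polynomial time. A permutation is \emph{separable} if it is built from the permutation of size one by direct sums $\oplus$ and skew sums. Permutations are given in one-line notation, and hardness refers to polynomial-time Turing reductions.

\begin{Theorem}\label{ThHard}
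Computing $r(w)$ for $w\in S_n$ is \#P-complete, even when $w$ is separable.
\end{Theorem}

The problem is clearly in \#P. We will reduce to it the permanent of $0/1$ matrices, which is \#P-complete by \cite{Va}. We first show that, on a certain family of permutations, $r(w)$ is a polynomial in the parameters of the family, up to factorials. We then find the permanent in the behaviour of this polynomial at points far away from the family.

\subsection{A family of separable permutations}

The Stanley symmetric function $F_w$ is the sum of $\prod_ix_i^{\ell(v_i)}$ over the length-additive factorizations $w=v_1v_2\cdots$ in which each $v_i$ has a decreasing reduced word. We use the following standard facts (see \cite{S1,FS} and \cite[Ch.~7]{S3}).
\begin{itemize}
\item We have $F_{w\oplus w'}=F_wF_{w'}$ and $F_{21}=p_1$.
\item The function $\omega F_w$ is the same sum as $F_w$, with increasing words instead of decreasing ones.
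\item We have $r(w)=\ell(w)!\,\ex(F_w)$, where $\ex$ is the ring morphism $h_k\mapsto1/k!$.
\end{itemize}

For a sequence of integers $t$, let $s_t=\det(h_{t_i-i+j})$. The Bernstein operators $\mathsf B_a=\sum_i(-1)^ih_{a+i}e_i^\perp$ satisfy $\mathsf B_{t_1}\cdots\mathsf B_{t_L}1=s_t$ (see \cite[I.5, Ex.~29]{M1}). Since $e_i^\perp(p_1g)=p_1e_i^\perp g+e_{i-1}^\perp g$, we also have
\begin{equation}\label{EqComm}
\mathsf B_a\,p_1=p_1\mathsf B_a-\mathsf B_{a+1}.
\end{equation}

For $w\in S_b$ and $a\ge b$, extend $w$ by fixed points and set
\[
w^{[a]}=[a+1,w(1),\dots,w(a)]\in S_{a+1}.
\]
This permutation is separable whenever $w$ is. The next lemma can be deduced from \cite[\S4]{S1}, but we give a direct proof.

\begin{lemma}\label{LemRow}
We have $F_{w^{[a]}}=\mathsf B_aF_w$.
\end{lemma}

\begin{proof}
A decreasing word in $S_{a+1}$ has length at most $a$, with equality only for $s_a\cdots s_1$. Moreover $w^{[a]}=s_a\cdots s_1\,(1\oplus w)$, and the lengths add. So $F_{w^{[a]}}$ has degree $a$ in $x_1$, and the coefficient of $x_1^a$ is $F_w(x_2,x_3,\dots)$. It follows that each $s_\lambda$ occurring in $F_{w^{[a]}}$ has $\lambda_1\le a$, and that the terms with $\lambda_1=a$ add up to $\mathsf B_aF_w$.

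In any reduced decomposition of $w^{[a]}$, the entry $a+1$ travels to the first position, through letters $s_a,\dots,s_1$ taken in this order. These letters lie in distinct increasing factors. Hence $\omega F_{w^{[a]}}$ vanishes in $a-1$ variables, which excludes the terms with $\lambda_1<a$.
\end{proof}

Fix integers $1\le m_1<\dots<m_n<L$, and set
\[
q(x)=\prod_{k=1}^n\,(1-x_1-\dots-x_{m_k}).
\]
Let $\Delta(l)=\prod_{i<j}(l_i-l_j)$ for $l=(l_1,\dots,l_L)$. To a polynomial $g=\sum_\gamma g_\gamma x^\gamma$ of degree at most $n$ we associate
\[
G_g(l)=\sum_\gamma g_\gamma\,\Delta(l+\gamma)\prod_{j=1}^L\ \prod_{i=\gamma_j+1}^n(l_j+i).
\]

\begin{proposition}\label{PropEval}
With an oracle computing $r(w)$ for separable $w$, one can evaluate $G_q$ at any rational point $l$, in time polynomial in $L$ and the binary length of $l$.
\end{proposition}

\begin{proof}
Call $l\in\mathbb Z^L$ \emph{admissible} if $l_L\ge1$ and $l_j\ge l_{j+1}+4$ for all $j<L$. In that case set $t_j=l_j-L+j$, so that $t_j\ge t_{j+1}+3$. Start from the permutation $w$ of size one. For $j=L,\dots,1$, first replace $w$ by $w\oplus21$ if $j$ is one of the $m_k$, and then replace $w$ by $w^{[t_j]}$. The inequalities on $t$ ensure that each step is allowed, and we end with a separable $w\in S_{t_1+1}$. By Lemma~\ref{LemRow},
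\[
F_w=\mathsf B_{t_1}\cdots\mathsf B_{t_{m_1}}\,p_1\,\mathsf B_{t_{m_1+1}}\cdots\mathsf B_{t_{m_n}}\,p_1\,\mathsf B_{t_{m_n+1}}\cdots\mathsf B_{t_L}1 .
\]
Move the factors $p_1$ to the left using \eqref{EqComm}. Since $\ex(p_1)=1$, we obtain $\ex(F_w)=\sum_\gamma q_\gamma\ex(s_{t+\gamma})$. Now $\ex(s_{t+\gamma})=\Delta(l+\gamma)/\prod_j(l_j+\gamma_j)!$, so that
\[
G_q(l)=\frac{r(w)}{\ell(w)!}\prod_{j=1}^L(l_j+n)! .
\]
Thus the oracle gives $G_q(l)$ at every admissible point with polynomially bounded entries.

The polynomial $G_q$ has integer coefficients and degree at most $\binom L2+nL$. The sum of the absolute values of its coefficients is at most $2^{L^{O(1)}}$. Let $l\in\mathbb Z^L$ be arbitrary and let $p$ be a prime. Then $l$ is congruent modulo $p$ to an admissible point with entries at most $L(p+4)$, so we can compute $G_q(l)$ modulo $p$. Doing this for the first primes, in polynomial number, gives $G_q(l)$ by the Chinese remainder theorem. (Small primes are used similarly in \cite{Va,BW}.) Finally, a rational point lies on a line through $0$ and an integer point, and we interpolate along this line.
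\end{proof}

\subsection{Proof of Theorem~\ref{ThHard}}

Let $M$ be an $n\times n$ matrix with entries in $\{0,1\}$. We may assume that $n\ge2$ and that $M$ has no zero row. Let $E$ be the set of the positions $(k,i)$ of its ones, and let $E_k$ be the part of $E$ in row $k$.

To each $e\in E$ we attach two indices $e^-$ and $e^+$. We arrange these $L=2|E|$ indices in $n$ consecutive blocks. The $k$-th block consists of the $e^-$ for $e\in E_k$, followed by the $e^+$ for $e\in E_k$. Let $m_k$ be the position of the last index $e^-$ of the $k$-th block.

The $k$-th factor of $q$ is then $\sigma_k-\sum_{e\in E_k}x_{e^-}$, where $\sigma_k$ is $1$ minus the sum of the variables of the previous blocks. Note that $\sigma_k$ is invariant under every exchange $x_{e^-}\leftrightarrow x_{e^+}$. Expanding the product gives $q=\sum_Sq_S$, where $S$ ranges over the subsets of $E$ with at most one element in each row, and
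\[
q_S=\prod_{e\in S}(-x_{e^-})\prod_{k\,:\,S\cap E_k=\emptyset}\sigma_k .
\]
If $e\notin S$, then $q_S$ is symmetric in $x_{e^-}$ and $x_{e^+}$. So $G_{q_S}$ is antisymmetric in $l_{e^-}$ and $l_{e^+}$, and is divisible by their difference.

Set $K=4n^{n+1}$. For $e=(k,i)\in E$, define
\[
\tau_e=Ki+\frac kK,\qquad \kappa_e=\frac1{\tau_e+1}\prod_{e'\in E\setminus\{e\}}\Big(1+\frac1{\tau_e-\tau_{e'}}\Big)^2 .
\]
For $e\ne e'$, we have $0<|\tau_e-\tau_{e'}|<n/K$ if $e$ and $e'$ are in the same column, and $|\tau_e-\tau_{e'}|>K-1$ otherwise. In particular each $\kappa_e$ is well defined and nonzero. We restrict $G_q$ to the line
\[
l_{e^-}=\tau_e,\qquad l_{e^+}=\tau_e-z\kappa_e ,
\]
with parameter $z$. By Proposition~\ref{PropEval} and interpolation, we can compute the resulting polynomial in $z$.

\begin{lemma}\label{LemCoeff}
Let $\psi(x)=x^2/(x^2-1)$. The coefficient of $z^{|E|-n}$ in this polynomial is $\pm CZ$, where
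\begin{align*}
C&=\prod_{e\in E}\Big(\kappa_e\prod_{i=1}^n(\tau_e+i)^2\Big)\prod_{\{e,e'\}\subseteq E}(\tau_e-\tau_{e'})^4,\\
Z&=\sum_{S}\ \prod_{\{e,e'\}\subseteq S}\psi(\tau_e-\tau_{e'}).
\end{align*}
Here $e\neq e'$, and the sum is over the sets $S\subseteq E$ with exactly one element in each row.
\end{lemma}

\begin{proof}
On the line, $G_{q_S}$ is divisible by $z^{|E|-|S|}$, so only the sets with $|S|=n$ contribute. For such a set, $q_S=(-1)^nx^\gamma$, where $\gamma$ is the indicator vector of $\{e^-\mid e\in S\}$. Hence
\[
G_{q_S}(l)=(-1)^n\,\Delta(l+\gamma)\prod_{j=1}^L\prod_{i=1}^n(l_j+i)\ \prod_{e\in S}\frac1{\tau_e+1}.
\]
Up to a sign independent of $S$, we can group the factors of $\Delta(l+\gamma)$ as follows. The pair $e^-,e^+$ gives $z\kappa_e$ if $e\notin S$, and $1+z\kappa_e$ if $e\in S$. For $e\ne e'$, put $x=\tau_e-\tau_{e'}$. The four factors comparing $e^\pm$ with $e'^\pm$ have product, at $z=0$,
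\[
x^4,\qquad x^4\Big(1+\frac1x\Big)^2,\qquad x^4\Big(1-\frac1x\Big)^2,\qquad x^4\Big(1+\frac1x\Big)^2\Big(1-\frac1x\Big)^2\psi(x),
\]
according to whether $S$ contains neither of them, only $e$, only $e'$, or both.

After dividing by $C$, each $e\in S$ therefore contributes
\[
\frac1{\kappa_e(\tau_e+1)}\prod_{e'\ne e}\Big(1+\frac1{\tau_e-\tau_{e'}}\Big)^2=1,
\]
and only the factors $\psi$ remain.
\end{proof}

It remains to compare $Z$ with the permanent of $M$. If $e$ and $e'$ are in the same column, then $|\psi(\tau_e-\tau_{e'})|\le2n^2/K^2$. Otherwise $1\le\psi(\tau_e-\tau_{e'})\le1+2/K^2$. So the term of $S$ in $Z$ is within $4n^2/K^2$ of $1$ if the columns of $S$ are distinct, and within $4n^2/K^2$ of $0$ if they are not. There are at most $n^n$ terms, hence
\[
|Z-\operatorname{per}M|\le 4n^{n+2}/K^2\le\tfrac14 .
\]
The permanent of $M$ is the integer nearest to $|Z|$. All the numbers above have polynomial binary length, and Theorem~\ref{ThHard} is proved.

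\subsection{Consequences}

The group $S_n$ is a standard parabolic subgroup of $B_n$, of $D_n$ and of the affine symmetric group, so computing $r(w)$ is also \#P-hard in these types. Two further problems inherit this hardness.

\begin{corollary}
Computing $\Sch_w(1,\dots,1)$ is \#P-complete. Computing the coefficient of $s_\lambda$ in $F_w$ is \#P-hard, with $\lambda$ given in unary.
\end{corollary}

\begin{proof}
Let $\ell=\ell(w)$, and let $Id_m$ be the identity of $S_m$. By Macdonald's identity (see \cite{FS}), we have
\[
\ell!\,\Sch_{Id_m\oplus w}(1,\dots,1)=\sum(i_1+m)\cdots(i_\ell+m),
\]
where the sum is over the reduced words of $w$. This is a polynomial in $m$ with leading coefficient $r(w)$, which we recover by interpolation. The first problem is in \#P because it counts pipe dreams.

Next, let $\lambda=(\ell,\ell-1,\dots,1)$ and $\mu=(\ell-1,\dots,1)$, so that $s_{\lambda/\mu}=p_1^\ell$. Then $r(w)=\langle F_w,p_1^\ell\rangle=\langle F_ws_\mu,s_\lambda\rangle$. By \cite{S1}, $s_\mu$ is the Stanley symmetric function of the longest element $w'$ of $S_\ell$. Hence $r(w)$ is the coefficient of $s_\lambda$ in $F_{w\oplus w'}$.
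\end{proof}

\begin{Question}\label{Quest}
Is there an FPRAS for $r(w)$ in type $D$, in type $\widetilde A$, or in an arbitrary Coxeter group, the running time being polynomial in the rank and in $\ell(w)$? In the affine case our proof of Theorem~\ref{ThVol} does not apply, since it uses the longest element. In type $D$, we know no analogue of \eqref{EqA} in which all the generators receive the same weight.
\end{Question}

\end{document}
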